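\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{ass}{Assumption}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{deff}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hh}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\En}{\mathcal E}
\newcommand{\Pp}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Stochastic Persistence of Magnetic Fields: the Nonlinear Dynamo Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Motivated by the problem of self-sustained magnetic fields, we study three-dimensional hyperviscous magnetohydrodynamics with a random force acting only on the velocity. We prove that the sign of the kinematic growth rate decides the fate of every nonzero magnetic field in the full nonlinear system. If the rate is positive, the field persists almost surely and there is a stationary measure with nonzero field. If it is negative, the field decays exponentially, however large it is initially. The proof uses an average Lyapunov function. Tightness of the projective process is obtained from Cartan's estimate along lines in the space of velocity paths. Finally, for all values of the viscosity and resistivity, we give an explicit force with a positive rate.
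\end{abstract}

\maketitle

\section{Introduction}

A conducting fluid that carries no magnetic field will never carry one. The set $\M_0=\{B=0\}$ is therefore invariant for magnetohydrodynamics (MHD), whatever mechanical force is applied, and it plays the role of an extinction set. The dynamo problem asks whether the motion of the fluid can keep the system away from $\M_0$ despite Ohmic losses \cite{AK,Rin}.

Most rigorous work concerns the \emph{kinematic} problem, in which the Lorentz force is dropped and $B$ solves a linear equation. Exponential growth is known for many flows, from the classical examples of Roberts and Childress \cite{Rob,Chi} to the recent ones in \cite{CSV,Row}. For the coupled equations there are nonlinear instability theorems \cite{GV,GVR,NFV}, which show that suitable small seeds reach a fixed size. They do not describe what happens next. The Lorentz force then changes the flow, and the field might collapse and return towards $\M_0$ along decaying directions. The question we address is the following.

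\begin{center}
\emph{Does kinematic dynamo action imply that the magnetic field\\ survives forever in the nonlinear system?}
\end{center}

We answer it for the randomly forced system on $\mathbb T^3=(\R/2\pi\mathbb Z)^3$
\begin{equation}\label{MHD}
\begin{aligned}
du&=\big[\nu_0\Delta u+\nu\Delta^3u-u\cdot\nabla u+B\cdot\nabla B-\nabla p+f\big]dt+\eps Q\,dW,\\
\partial_tB&=\eta\Delta B+\curl(u\times B),\qquad \operatorname{div}u=\operatorname{div}B=0 .
\end{aligned}
\end{equation}
Here $\nu_0\ge0$ and $\nu,\eta>0$ are arbitrary. The hyperviscous term makes the system globally well posed. The induction equation is the physical one, and it is not forced. With $\lambda$ denoting the kinematic growth rate, we prove:
\begin{itemize}
\item If $\lambda>0$, every nonzero seed persists almost surely (Theorem \ref{main}).
\item If $\lambda<0$, every nonzero field decays at the rate $\lambda$. In particular, there is no subcritical dynamo (Theorem \ref{main}).
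\item A steady kinematic dynamo whose flow is energy stable keeps its growth rate under weak noise (Theorem \ref{robust}). This gives $\lambda>0$ for an explicit force and all $\nu_0,\nu,\eta$ (Theorem \ref{abc}).
\end{itemize}
We know of no earlier theorem showing that all seeds survive in a three-dimensional MHD system.

In finite dimensions, the passage from a positive transverse exponent to persistence is understood through average Lyapunov functions \cite{Ben}. It has been carried out for the Lorenz system \cite{CZH}, for Lorenz 96 \cite{BBPS} and for Galerkin truncations of Navier--Stokes \cite{HS}. F\"oldes and Stacy \cite{FS} extended the method to infinite dimensions, and we take our strategy from them. One blows up $\M_0$ by polar coordinates $B=rb$, proves that the projective variable $b$ is tight, and averages the drift of $V=-\log r$ against invariant measures. In \cite{FS} tightness comes from the cone of nonnegative functions, and the authors point out that a general equation would need nondegenerate noise. A magnetic field has no sign, so two difficulties appear.

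First, $b$ could escape to high frequencies, where $B$ decays arbitrarily fast. For linear equations driven by two-dimensional Navier--Stokes, this was excluded by Hairer, Punshon-Smith, Rosati and Yoo \cite{HPRY}, who showed that noise returns mass to low frequencies. We need such a bound in three dimensions, and while the field acts back on the flow. We use the fact that a Fourier coefficient of $B(1)$ is an entire function of the velocity path. We join the true path to a favourable one by a line. Cartan's estimate shows that the coefficient is rarely small on this line, and Girsanov's theorem shows that nearby points of the line have almost the same law. Cartan-type estimates are a familiar tool for quasi-periodic cocycles \cite{BG} and for small-ball bounds \cite{NSV}. Following a single low mode of $B$ is also the approach of \cite{Row}.

Second, $b$ could remain in a slowly growing direction. We rule this out by an irreducibility argument in the spirit of Furstenberg and Kifer \cite{FK}. For linear cocycles over two-dimensional Navier--Stokes, the stronger property of uniqueness of the projective measure was proved in \cite{LLL,PR}.

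Our results have limits. They require hyperviscosity and noise on all velocity modes. They do not cover $\lambda=0$, and the force in our example depends on $\eta$, so we make no claim about fast dynamos.

We fix the setting in Section \ref{sec:def} and state the results in Section \ref{sec:main}. Section \ref{sec:tools} collects the estimates used in the proofs, which are given in Section \ref{sec:proofs}. Section \ref{sec:ex} contains the example.

\section{Definitions and Assumptions}\label{sec:def}

Let $\Hh$ be the space of real, mean-zero, divergence-free $L^2$ fields on $\mathbb T^3$ with normalized measure. Let $A=-\Delta$, and let $\Hh^s$ be the Sobolev space with norm $\|v\|_s=\|A^{s/2}v\|$. A subscript $\C$ denotes complexification, and $\Pi_\kappa$ is the projection onto frequencies $|k|\le\kappa$. We write
\[
D=\nu_0A+\nu A^3,\qquad N(v)=\mathbf P(v\cdot\nabla v),\qquad T_vB=\curl(v\times B),
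\]
where $\mathbf P$ is the Leray projection. The process $W$ is a cylindrical Wiener process on $\Hh$.

\begin{ass}\label{as1}
We have $f\in\Hh$ and $\eps\in(0,1]$, and $Q$ is a linear isomorphism from $\Hh$ onto $\Hh^2$.
\end{ass}

An example is $Q=A^{-1}$. Assumption \ref{as1} is in force throughout. The constants $c,C$ may depend on $\nu_0,\nu,\eta,f,Q$, but not on $\eps$ or on the initial condition. The constants $C_p$ also depend on $p$. We set $\ell=1+\log(1/\eps)$.

\subsection{Solutions}
For $X=(u,B)$ put
\[
\En(X)=1+\|u\|^2+\|B\|^2,\qquad K(X)=1+\|u\|_3+\|B\|_3 .
\]
Since the embedding $\Hh^2\subset\Hh$ is Hilbert--Schmidt, so is $Q$. The stochastic convolution $z(t)=\int_0^te^{-(t-s)D}Q\,dW_s$ has continuous paths in $\Hh^s$ for $s<7/2$, and its supremum on $[0,1]$ has all moments \cite{DPZ}.

Subtracting $\eps z$ and using Galerkin approximation gives, for each $X_0\in\Hh\times\Hh$, a global solution with $u\in C_t\Hh\cap L^2_t\Hh^3$ and $B\in C_t\Hh\cap L^2_t\Hh^1$. For two solutions with the same noise, the difference $\delta X$ satisfies
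\begin{equation}\label{diff}
\tfrac{d}{dt}\|\delta X\|^2+\nu\|\delta u\|_3^2\le C\big(\|u\|_3+\|B\|_1^2\big)\|\delta X\|^2 .
\end{equation}
Hence the solution is pathwise unique. It is a measurable function of $(X_0,W)$ and is continuous in $X_0$.

\subsection{The Kinematic Growth Rate}
Let $\U_T=L^2(0,T;\Hh^2_\C)$, with norm $|\cdot|_T$. For $w\in\U_T$, let $S^w_{s,t}$ be the solution operator of
\[
\partial_t\beta=-\eta A\beta+T_w\beta ,
\]
and put $S^w_t=S^w_{0,t}$. Thus $B(t)=S^u_tB_0$ in \eqref{MHD}.

When $B=0$, the velocity solves the hyperviscous Navier--Stokes equations. These have a unique stationary measure $\mu_0$ (Lemma \ref{unique}).

\begin{deff}
Let $u$ be the stationary solution with $B=0$. The \emph{kinematic growth rate} is the almost sure constant $\lambda=\lim_{n\to\infty}\frac1n\log\|S^u_n\|\in[-\infty,\infty)$, which exists by the subadditive ergodic theorem.
\end{deff}

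\subsection{The Projective Process}
Let
\[
\M=\{Z=(u,r,b)\in\Hh\times[0,\infty)\times\Hh:\ \|b\|=1\},\qquad \M_0=\{r=0\},\qquad\M_+=\{r>0\}.
\]
Given $Z_0\in\M$, solve \eqref{MHD} from $(u_0,r_0b_0)$ and set $\beta(t)=S^u_tb_0$. This field never vanishes, by Lemmas \ref{induction} and \ref{moments}. Define
\[
Z_n=\big(u(n),\ r_0\|\beta(n)\|,\ \beta(n)/\|\beta(n)\|\big),\qquad \xi=\log\|\beta(1)\| .
\]
By \eqref{diff} and Lemma \ref{induction}(i), both $Z_1$ and $\xi$ are pathwise continuous in $Z_0$. So $(Z_n)$ is a Feller chain, and we denote its transition operator by $\Pp$. The sets $\M_0$ and $\M_+$ are invariant, and on $\M_0$ the chain describes the kinematic problem.

We regard $\En$ and $K$ as functions on $\M$ through $X=(u,rb)$. We also write $\Lambda(\beta)=\|\beta\|_1^2/\|\beta\|^2$. The average Lyapunov function is $V=-\log r$. Its one-step drift extends from $\M_+$ to $\M$ as
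\[
H(Z)=-\E_Z\,\xi .
\]

\section{Main Results}\label{sec:main}

\begin{thm}\label{main}
The rate $\lambda$ is finite, and the following statements hold.
\begin{enumerate}
\item[(i)] Suppose $\lambda>0$. For every $\delta>0$ there is $c_\delta>0$ such that, for all $X_0\in\Hh\times\Hh$ with $B_0\ne0$,
\[
\liminf_{T\to\infty}\frac1T\big|\{t\le T:\ \|B(t)\|\ge c_\delta\}\big|\ge1-\delta\qquad\text{a.s.}
\]
Moreover, \eqref{MHD} has a stationary measure $\mu_+$ with $\mu_+(B=0)=0$.
\item[(ii)] Suppose $\lambda<0$. For all $X_0$ with $B_0\neq0$ we have $\frac1t\log\|B(t)\|\to\lambda$ almost surely, and $\mu_0\otimes\delta_0$ is the only stationary measure.
\end{enumerate}
\end{thm}

The noise need not be small in Theorem \ref{main}. The proof rests on two lemmas. The first replaces the positivity used in \cite{FS}.

\begin{lem}\label{tight}
For every $p\ge1$ there are $p',q\ge p$, $a,a'\ge1$ and $\gamma<1$, all independent of $\eps$, such that $\V_p=\Lambda(b)^p+aK^{p'}+a'\En^q$ satisfies
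\[
\Pp\V_p\le\gamma\V_p+C_p\ell^{8p},\qquad \E_Z|\xi|^p\le C_p\big(\V_p(Z)+\ell^{8p}\big).
\]
\end{lem}

\begin{lem}\label{exponent}
Every $\Pp$-invariant probability measure $\pi$ with $\pi(\M_0)=1$ satisfies $\pi H=-\lambda$.
\end{lem}

The next theorem gives a way to check that $\lambda>0$. It is a stochastic stability statement of the kind studied for matrices in \cite{LY}.

\begin{thm}\label{robust}
Let $\bar u\in\Hh$ be smooth and let $f=D\bar u+N(\bar u)$. Assume that
\begin{equation}\label{stable}
|\ip{w\cdot\nabla\bar u}{w}|\le\tfrac12\ip{Dw}{w}\qquad\text{for all }w\in\Hh^3 .
\end{equation}
Let $\lambda_0$ be the largest real part of an eigenvalue of $L=-\eta A+T_{\bar u}$ on $\Hh_\C$. If $\lambda_0>0$, then $\liminf_{\eps\to0}\lambda(\eps)\ge\lambda_0$.
\end{thm}

\section{Preliminary Estimates}\label{sec:tools}

\subsection{Regularity and Moments}

\begin{lem}\label{induction}
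\begin{enumerate}
\item[(i)] The map $w\mapsto S^w_T$ is holomorphic on $\U_T$, and $\|S^w_t\|\le e^{C|w|_T^2}$ for $t\le T$. In particular, this map is Lipschitz on bounded sets.
\item[(ii)] Let $w$ be real with $\sup_{[0,1]}\|w\|_3\le\rho$, where $\rho\ge1$. Let $\beta(t)=S^w_t\beta_0$ and $m=\sup_{[0,1]}\|\beta\|$. Then, for $0<t\le1$,
\[
\|\beta(t)\|_3\le\|\beta_0\|_3+C\rho^4m,\qquad \|\beta(t)\|_3\le C(t^{-3/2}+\rho^3)m .
\]
\item[(iii)] If in addition $\beta_0\ne0$, then $\beta$ does not vanish, and
\[
\Lambda(\beta(1))\le C\rho^2\big(\rho^2+\log^+(\|\beta_0\|/\|\beta(1)\|)\big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Since $\Hh^2\subset L^\infty$, we have
\begin{equation}\label{L2}
\tfrac{d}{dt}\|\beta\|^2+\eta\|\beta\|_1^2\le C\|w\|_2^2\|\beta\|^2 .
\end{equation}
This gives the bound in (i). It also shows that $\beta\mapsto(\partial_t\beta+\eta A\beta-T_w\beta,\beta(0))$ is an isomorphism from $L^2_t\Hh^1_\C\cap H^1_t\Hh^{-1}_\C$ onto $L^2_t\Hh^{-1}_\C\times\Hh_\C$. This operator is a continuous affine function of $w$, so its inverse is holomorphic in $w$. The Lipschitz bound follows from Cauchy's estimate.

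Since $\Hh^3$ is an algebra, $\frac d{dt}\|\beta\|_3^2+\eta\|\beta\|_4^2\le C\rho^2\|\beta\|_3^2$. Using $\|\beta\|_3\le\|\beta\|^{1/4}\|\beta\|_4^{3/4}$, we find that $x=\|\beta\|_3^2$ satisfies $x'+cm^{-2/3}x^{4/3}\le C\rho^8m^2$. This implies (ii).

For (iii) we use the log-convexity argument of \cite{BT}. As long as $\beta\ne0$, the quotient $\Lambda=\Lambda(\beta(t))$ satisfies
\[
\Lambda'=\frac{-2\eta\|(A-\Lambda)\beta\|^2+2\ip{(A-\Lambda)\beta}{T_w\beta}}{\|\beta\|^2}\le\frac{\|T_w\beta\|^2}{2\eta\|\beta\|^2}\le C\rho^2\Lambda .
\]
So $\Lambda$ stays finite for $t>0$. As $(\log\|\beta\|^2)'\ge-C\Lambda-C\rho^2$, the field cannot vanish. Integrating $(t\Lambda)'\le C\rho^2\Lambda$ gives $\Lambda(\beta(1))\le C\rho^2\int_0^1\Lambda\,dt$. Dividing \eqref{L2} by $\|\beta\|^2$ bounds this integral as claimed.
\end{proof}

For a solution of \eqref{MHD} define
\[
R=1+\sup_{[0,1]}\big(\|u\|_3+\|B\|_3\big)+\sup_{0\le s<t\le1}\frac{\|u(t)-u(s)\|_2}{|t-s|^{1/18}} ,
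\]
and let $R_n$ be the same quantity on $[n,n+1]$. We write $\En_n=\En(X(n))$ and $K_n=K(X(n))$.

\begin{lem}\label{moments}
There is $\gamma_0\in(0,1)$ such that, for all $p\ge1$,
\[
\E\,\En_1^p\le\gamma_0\En_0^p+C_p,\qquad \E K_1^p\le C_p\En_0^{C_p},\qquad \E R^p\le C_pK_0^{C_p}.
\]
Also, $K(X(t))$ is almost surely locally bounded on $(0,\infty)$.
\end{lem}

\begin{proof}
The nonlinear terms conserve $\En$. It\^o's formula therefore gives the first bound, together with $\E\sup_{[0,1]}\En^p\le C_p\En_0^p$.

Since $L^1\subset H^{-5/3}$, we have $\|N(v)\|_{-8/3}\le C\|v\|^2$. The operator $e^{-tD}$ maps $\Hh^{-8/3}$ to $\Hh^3$ with norm at most $Ct^{-17/18}$. The mild formulation yields
\[
\|u(t)\|_3\le\|e^{-tD}u_0\|_3+C\sup_{[0,1]}\En+\|z(t)\|_3 .
\]
Lemma \ref{induction}(ii), applied on $[0,1]$ or on a subinterval away from $0$, gives the corresponding bounds for $\|B\|_3$.

Finally, the equation shows that $u$ is $\frac13$-H\"older in $\Hh^{-3}$, with seminorm at most $C\sup(\|u\|_3+\En)$ plus that of $QW$. Interpolation with $\Hh^3$ gives the exponent $\frac1{18}$ in $\Hh^2$.
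\end{proof}

\subsection{Shifting the Noise}
For a progressively measurable $\Hh$-valued process $g$ on $[0,T]$, with $T\le\infty$, put $W^g=W+\int_0^\cdot g\,dt$ and $I=\int_0^T\|g\|^2dt$.

\begin{lem}\label{girsanov}
Suppose $I<\infty$ almost surely. Then the law of $W^g$ is absolutely continuous with respect to that of $W$. Moreover, for every measurable set $E$ and every $J>0$,
\[
\Prb(W\in E)\le\Prb(W^g\in E)+\sqrt J+\Prb(I>J).
\]
\end{lem}

\begin{proof}
Set $g$ to zero once $\int_0^t\|g\|^2$ reaches $J$. By Girsanov's theorem, the resulting shift of $W$ is a Wiener process under an equivalent measure. This measure has relative entropy at most $J/2$, so Pinsker's inequality gives the estimate. Letting $J\to\infty$ gives absolute continuity.
\end{proof}

Let $(u,B)$ solve \eqref{MHD} with $K_0<\infty$. Let $y$ be a real adapted path, bounded in $\Hh^3$, with $y'+Dy\in L^2_t\Hh^2$. For $\delta\in\R$ put $\tilde u=u+\delta y$ and $\tilde B=S^{\tilde u}B_0$. Then $(\tilde u,\tilde B)$ is the solution of \eqref{MHD} with initial condition $(u_0+\delta y(0),B_0)$ and noise $W^{g_\delta}$, where
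\begin{equation}\label{shift}
\eps Qg_\delta=\delta(y'+Dy)+N(\tilde u)-N(u)-N(\tilde B)+N(B).
\end{equation}
The right side lies in $\Hh^2$, the range of $Q$, because
\begin{equation}\label{Nlip}
\|N(v)-N(v')\|_2\le C(\|v\|_3+\|v'\|_3)\|v-v'\|_3 .
\end{equation}
This is our reason for taking hyperviscosity of order three. Girsanov's theorem is used in a similar way for hyperviscous fluids in \cite{Fer}.

\begin{lem}\label{unique}
When $B=0$, the chain $(u(n))$ has a unique invariant measure $\mu_0$, and $\mu_0$ is stationary in continuous time.
\end{lem}

\begin{proof}
Existence follows from Lemma \ref{moments} and the Krylov--Bogoliubov argument. Every invariant measure is carried by $\Hh^3$. Given $u_0,u_0'\in\Hh^3$, apply \eqref{shift} with $\delta=1$ and $y=(1-t)^+e^{-tD}(u_0'-u_0)$. By Lemma \ref{girsanov}, the law of $(u(t))_{t\ge1}$ started from $u_0$ is absolutely continuous with respect to the one started from $u_0'$. By the ergodic theorem, any two ergodic measures coincide. The evolution of $\mu_0$ by any time is again invariant for the chain, so it equals $\mu_0$.
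\end{proof}

\subsection{Small Values Along Lines}
We use Cartan's estimate in the following form \cite[Lecture 11, Theorem 4]{Lev}. Let $\phi$ be entire and $M\ge1$. If $|\phi(-1)|\ge e^{-M}$ and $|\phi(\delta)|\le e^M$ for all complex $|\delta|\le12$, then
\begin{equation}\label{cartan}
\big|\{\delta\in[0,1]:|\phi(\delta)|<e^{-t}\}\big|\le Ce^{-t/(2M)}\qquad\text{for all }t\ge0,
\end{equation}
with an absolute constant $C$.

\begin{lem}\label{line}
Fix $X_0$ with $K_0<\infty$, a holomorphic function $F:\U_T\to\C$, and a path $y$ as in \eqref{shift} with $y(0)=0$. Suppose there are constants $M,J\ge1$ and an event $\Omega_0$ on which:
\begin{enumerate}
\item[(a)] $|F(u-y)|\ge e^{-M}$;
\item[(b)] $|F(u+\delta y)|\le e^M$ for all complex $|\delta|\le12$;
\item[(c)] $\int_0^T\|g_\delta\|^2dt\le\delta^2J$ for all $\delta\in[0,1]$.
\end{enumerate}
Then, for all $t\ge0$,
\[
\Prb\big(|F(u)|<e^{-t}\big)\le2\Prb(\Omega_0^c)+CJ^{1/4}e^{-t/(4M)} .
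\]
\end{lem}

\begin{proof}
The path $u+\delta y$ is the velocity produced by the noise $W^{g_\delta}$. So for $0\le\delta\le\delta_0\le1$, Lemma \ref{girsanov} gives
\[
\Prb(|F(u)|<e^{-t})\le\Prb(|F(u+\delta y)|<e^{-t})+\delta_0\sqrt J+\Prb(\Omega_0^c).
\]
Average over $\delta\in[0,\delta_0]$ and apply \eqref{cartan} on $\Omega_0$. The first term on the right is then at most $\Prb(\Omega_0^c)+C\delta_0^{-1}e^{-t/(2M)}$. Now take $\delta_0=J^{-1/4}e^{-t/(4M)}$.
\end{proof}

We will choose $y$ so that $u-y$ is close to a prescribed deterministic path $h$. For $\kappa\ge1$, define $y$ by
\begin{equation}\label{filter}
y'=\kappa\big(\Pi_\kappa(u-h)-y\big),\qquad y(0)=0 .
\end{equation}
This path is adapted. Let $T\geq1$ be an integer. Suppose that $R_n\le\rho$ for all $n<T$, and that $h$ is piecewise constant in time, with a bounded number of pieces and $\|h\|_3\le C$. Since $y(t)=\kappa\int_0^te^{-\kappa(t-s)}\Pi_\kappa(u-h)(s)\,ds$, we obtain
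\begin{equation}\label{filterbounds}
\|y\|_3\le C\rho,\qquad\|y'+Dy\|_2\le C\kappa^5\rho,\qquad|u-y-h|_T\le C\sqrt T\rho\,\kappa^{-1/18}.
\end{equation}
For the last bound, the frequency cutoff contributes $\kappa^{-1}$ and the H\"older continuity of $u$ contributes $\kappa^{-1/18}$. The initial layer and each jump of $h$ contribute $\kappa^{-1/2}$.

\section{Proofs}\label{sec:proofs}

We repeatedly use the following identity, valid for $a\cdot k=0$ and $v\cdot q=0$:
\begin{equation}\label{mode}
T_{ve^{iq\cdot x}}\big(ae^{ik\cdot x}\big)=i\big[(a\cdot q)v-(v\cdot k)a\big]e^{i(k+q)\cdot x}.
\end{equation}

\subsection{Proof of Lemma \ref{tight}}
We first find one velocity that moves some of the field to the lowest frequencies.

\begin{lem}\label{good}
Let $b\in\Hh^1$ be a unit vector and $\Lambda=\Lambda(b)$. There are a real time-independent field $h$ with $\|h\|_3\le1$ and a unit vector $e\in\Pi_1\Hh_\C$ such that $|\ip{S^h_1b}{e}|\ge c\Lambda^{-7}$.
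\end{lem}

\begin{proof}
At least half of $\|b\|^2$ lies in the frequencies $|k|^2\le2\Lambda$. So one of these has a coefficient $a=\hat b(k)$ with $|a|\ge c\Lambda^{-3/4}$. Choose a coordinate vector $m$ with $|a\cdot m|\ge|a|/\sqrt3$. Since $a\cdot k=0$, the vector $q=m-k$ is nonzero and $a\cdot q=a\cdot m$.

Let $v$ be a real unit vector orthogonal to $k$ and $m$. Put $e=ve^{im\cdot x}$ and $h_0=ve^{iq\cdot x}$. By \eqref{mode} and Duhamel's formula,
\[
\Big|\frac{d}{d\zeta}\Big|_{\zeta=0}\ip{S_1^{\zeta h_0}b}{e}\Big|=|a\cdot m|\int_0^1e^{-\eta(1-t)-\eta t|k|^2}dt\ge c\Lambda^{-7/4}.
\]
This derivative is complex linear in $h_0$, and $\|h_0\|_3\le C\Lambda^{3/2}$. Normalizing the real or the imaginary part of $h_0$ therefore gives a real $h_1$ with $\|h_1\|_3=1$ such that $\phi(\zeta)=\ip{S_1^{\zeta h_1}b}{e}$ has $|\phi'(0)|\ge d:=c\Lambda^{-13/4}$.

By Lemma \ref{induction}(i), $|\phi''|\le C$ on the unit disc. Hence $|\phi(\zeta)-\phi(0)|\ge cd^2$ when $\zeta$ is a small fixed multiple of $d$. One of $h=0$ and $h=\zeta h_1$ has the required property.
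\end{proof}

\begin{proof}[Proof of Lemma \ref{tight}]
We may assume that $K_0$ and $\Lambda_0=\Lambda(b_0)$ are finite. Put $\ell_0=\ell+\log\Lambda_0$ and $Y=\max(-\xi,0)$.

\emph{Step 1: the tail of $Y$.} Take $h$ and $e$ from Lemma \ref{good} for $b_0$, and let $F(w)=\ip{S_1^wb_0}{e}$. Then $|F(u)|\le e^\xi$. Fix $\rho\ge\ell_0$ and let $\Omega_0=\{R\le\rho\}$. Define $y$ by \eqref{filter} with $\kappa=e^{C_1\rho^2}$. We check the hypotheses of Lemma \ref{line} with $T=1$.

If $C_1$ is large, then \eqref{filterbounds} and the Lipschitz continuity of $F$ near $h$ give $|F(u-y)|\ge c\Lambda_0^{-7}\ge e^{-C\rho}$ on $\Omega_0$. By Lemma \ref{induction}(i), $|F(u+\delta y)|\le e^{C\rho^2}$ for $|\delta|\le12$. So (a) and (b) hold with $M=C\rho^2$.

For $\delta\in[0,1]$, the $\Hh^3$ energy estimate gives
\[
\tfrac d{dt}\|\tilde B-B\|_3^2\le C\|\tilde u\|_3^2\|\tilde B-B\|_3^2+C\delta^2\|y\|_3^2\|B\|_3^2 .
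\]
Thus $\|\tilde B-B\|_3\le\delta e^{C\rho^2}$ on $\Omega_0$. Combining this with \eqref{shift}, \eqref{Nlip}, \eqref{filterbounds} and $\eps^{-1}\le e^\rho$, we get (c) with $J=e^{C\rho^2}$.

Apply Lemma \ref{line} with $t=C_2\rho^4$, where $C_2$ is large. This gives
\[
\Prb(Y>C_2\rho^4)\le2\Prb(R>\rho)+Ce^{-\rho^2}\qquad\text{for all }\rho\ge\ell_0 .
\]
Integrating in $\rho$, we obtain $\E Y^p\le C_p(\ell_0^{4p}+\E R^{4p})$.

\emph{Step 2: the drift inequality.} Lemma \ref{induction} gives $-Y\le\xi\le CR^2$ and $\Lambda(b_1)\le CR^2(R^2+Y)$. By Step 1 and Lemma \ref{moments}, there is $p'\ge p$ such that
\[
\E|\xi|^p+\E\Lambda(b_1)^p\le C_p\big(\ell_0^{8p}+K_0^{p'}\big)\le\tfrac12\Lambda_0^p+C_p'\big(\ell^{8p}+K_0^{p'}\big).
\]
The second inequality holds because $\ell_0$ is only logarithmic in $\Lambda_0$. This proves the bound on $\xi$.

By Lemma \ref{moments}, $\Pp K^{p'}\le C_p''\En^q$ for some $q\ge p$, and $\Pp\En^q\le\gamma_0\En^q+C_q$. Take $a=2C_p'$ and $\gamma=(1+\gamma_0)/2$. Then choose $a'$ so large that $aC_p''+a'\gamma_0\le a'\gamma$. The drift inequality follows.
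\end{proof}

We record three consequences.

First, $\V_p$ has compact sublevel sets, and $\V_p(Z_1)<\infty$ almost surely for every $Z_0$. Iterating the drift inequality and truncating $\V_p$ shows that every invariant probability measure $\pi$ satisfies
\begin{equation}\label{invbound}
\pi\V_p\le C_p\ell^{8p}.
\end{equation}

Second, $\M_0$ carries an invariant measure, by the Krylov--Bogoliubov argument.

Third, fix $\eps$. Then $\pi\mapsto\pi H$ is weakly continuous on every set $\{\pi:\pi\V_2\le C'\}$. Indeed, $H$ is continuous on $\{\V_2\le M\}$, because $\xi$ is pathwise continuous and has bounded second moments there. Also $H^2$ is bounded by a multiple of $\V_2$. Extending $H$ from this compact set to a bounded continuous function of size $O(M^{1/2})$ changes $\pi H$ by $O(M^{-1/2})$.

\subsection{Proof of Lemma \ref{exponent}}
We first show that the velocity can couple any two directions.

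\begin{lem}\label{irreducible}
For all nonzero $b\in\Hh$ and $\varphi\in\Hh_\C$, there is a real $h\in\U_1$ with $\ip{S^h_1b}{\varphi}\ne0$.
\end{lem}

\begin{proof}
Suppose not. By holomorphy, $\ip{S^h_1b}{\varphi}=0$ for all complex $h$. Put $b'=e^{-\eta A/2}b$ and $\varphi'=e^{-\eta A/2}\varphi$. Let $\mathcal A$ be the unital algebra generated by the $T_v$, where $v\in\Hh_\C$ is a trigonometric polynomial. Let $\mathcal S$ be the space of smooth $\beta\in\Hh_\C$ such that $\ip{G\beta}{\varphi'}=0$ for all $G\in\mathcal A$. This space is $\mathcal A$-invariant and closed in $C^\infty$.

\emph{Step 1: $b'\in\mathcal S$.} Take $h=\sum_{j=1}^n\zeta_j\tau^{-1}v_j\mathbf 1_{I_j}$, where $I_1,\dots,I_n$ are consecutive intervals of length $\tau$ starting at $1/2$. Apply $\partial_{\zeta_1}\cdots\partial_{\zeta_n}$ at $\zeta=0$ and let $\tau\to0$. Duhamel's formula gives $\ip{T_{v_n}\cdots T_{v_1}b'}{\varphi'}=0$.

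\emph{Step 2: separating frequencies.} For real $v\perp q$, two applications of \eqref{mode} give
\[
T_{ve^{-iq\cdot x}}T_{ve^{iq\cdot x}}=(v\cdot\nabla)^2 .
\]
Taking for $v$ the coordinate vectors and their pairwise sums, we find that every $\partial_i\partial_j$ lies in $\mathcal A$.

Let $\beta\in\mathcal S$ have Fourier coefficients with Gaussian decay, and let $x_0\in\R^3$. The series $\sum_n(x_0\cdot\nabla)^{2n}\beta/(2n)!$ converges in $C^\infty$. Its sum is the field with coefficients $\cos(k\cdot x_0)\hat\beta(k)$, which therefore lies in $\mathcal S$. Integrating in $x_0$ against $\cos(m\cdot x_0)$ shows that the part of $\beta$ with frequencies $\pm m$ lies in $\mathcal S$. Applying this to $b'$, we see that $\mathcal S$ contains $\beta=ae^{ik\cdot x}+\bar ae^{-ik\cdot x}$ for some $k$ and some $a\ne0$.

\emph{Step 3: reaching all modes.} Let $m$ be a frequency with $a\cdot m\ne0$, and put $q=m-k\neq0$. For $v\perp q$, the field $T_{ve^{iq\cdot x}}\beta$ has frequencies $m$ and $m-2k\ne\pm m$. By Step 2,
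\[
[(a\cdot q)v-(v\cdot k)a]e^{im\cdot x}\in\mathcal S .
\]
If the bracket vanishes, its dot product with $q$ gives $v\cdot k=0$, and then $v=0$. So the bracket is a bijection from $q^\perp$ to $m^\perp$. Hence $\mathcal S$ contains every mode of frequency $m$.

Now let $m'\neq0$ satisfy $a\cdot m'=0$. Then $m'$ is not parallel to $m$, so there is $a'\perp m$ with $a'\cdot m'\ne0$. Repeating the argument from $a'e^{im\cdot x}$ gives every mode of frequency $m'$. Thus $\mathcal S$ contains all modes, and $\varphi'=0$. This is a contradiction.
\end{proof}

We use the following part of Ruelle's multiplicative ergodic theorem \cite[Section 2]{Rue}. Let $(G_n)$ be a stationary ergodic sequence of compact operators on a separable Hilbert space, with $\E\log^+\|G_1\|<\infty$ and top exponent $\lambda>-\infty$. Then there is a proper closed subspace $E$, a measurable function of the sequence, such that almost surely $\frac1n\log\|G_n\cdots G_1v\|\to\lambda$ for all $v\notin E$.

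\begin{proof}[Proof of Lemma \ref{exponent}]
Start the chain from $\pi$. By Lemma \ref{unique}, $u$ is the stationary kinematic velocity. By \eqref{invbound}, $\xi$ is integrable. So, by Birkhoff's theorem, $\frac1n\log\|S_n^ub_0\|$ converges almost surely to a limit with mean $-\pi H$. This limit is at most $\lambda$, and therefore $\lambda>-\infty$.

For a velocity path $w$, let $E(w)$ be Ruelle's subspace for the compact operators $(S^w_{n,n+1})_{n\ge1}$. Where it is not defined, put $E(w)=\{0\}$. It depends only on the restriction of $w$ to $[1,\infty)$. Let $F(w)$ be the projection of $S^w_1b_0$ onto $E(w)^\perp$. It suffices to prove that $F(u)\ne0$ almost surely, for each fixed $u_0\in\Hh^3$ and $b_0$.

Let $\mathcal Y$ be a countable set of real smooth paths with compact support in $(0,1)$ that is dense in the real part of $\U_1$. For $y\in\mathcal Y$ we have $E(w+\delta y)=E(w)$, so $\delta\mapsto F(w+\delta y)$ is real analytic. Put
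\[
\mathcal N_y=\{w:\ F(w)=0\text{ and }F(w+\delta y)\ne0\text{ for some }\delta\in\R\}.
\]
By Lemma \ref{irreducible} and density, $\{F=0\}=\bigcup_{y\in\mathcal Y}\mathcal N_y$.

By analyticity, each line $\delta\mapsto w+\delta y$ meets $\mathcal N_y$ at most countably often. Fubini's theorem then gives $\Prb(u+\delta y\in\mathcal N_y)=0$ for almost every $\delta$. Since $B=0$ here, the drift $g_\delta$ in \eqref{shift} is supported in $(0,1)$, and $\int\|g_\delta\|^2dt\to0$ almost surely as $\delta\to0$. Lemma \ref{girsanov} gives $\Prb(u\in\mathcal N_y)=0$, which completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We now run the occupation measure argument of \cite{Ben,FS}. In this subsection $\eps$ is fixed, and constants may depend on it. Finiteness of $\lambda$ was shown above.

\emph{Step 1: occupation measures.} Fix $Z_0\in\M$ and let $\pi_n=\frac1n\sum_{j=1}^n\delta_{Z_j}$. Conditionally on $Z_1$, Lemmas \ref{tight} and \ref{moments} bound all moments of $\V_p(Z_n)$, of $R_n$ and of the increments of $\log\|\beta(n)\|$, uniformly in $n\ge1$. The strong law for martingale differences and the drift inequality then give, almost surely,
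\begin{equation}\label{slln}
\limsup_{n\to\infty}\pi_n\V_p\le C_p,\qquad\limsup_{n\to\infty}\frac1n\sum_{j=1}^nR_j^2\le C,\qquad\frac1n\log\|\beta(n)\|+\pi_nH\to0 .
\end{equation}
By the Borel--Cantelli lemma, we also have $R_n^2=o(n)$.

It follows that $(\pi_n)$ is tight. The same strong law gives $\pi_n(\Pp\phi-\phi)\to0$ for all $\phi$ in a countable determining family of bounded continuous functions. Since the chain is Feller, every limit point $\pi$ is invariant. Moreover, $\pi_nH\to\pi H$ along the corresponding subsequence.

\emph{Step 2: averages of $H$.} Let $\pi$ be invariant and carried by $\M_+$. Under $\pi$ the sequence $\log r_n$ is stationary, so $\frac1n(\log r_n-\log r_0)\to0$ in probability. Birkhoff's theorem gives $\pi H=0$. A general invariant measure splits into invariant parts on $\M_0$ and $\M_+$. Lemma \ref{exponent} therefore yields
\begin{equation}\label{avg}
\pi H=-\lambda\,\pi(\M_0)\qquad\text{for every invariant }\pi .
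\end{equation}
Combining this with \eqref{slln}, we obtain
\begin{equation}\label{kin}
\tfrac1n\log\|\beta(n)\|\to\lambda\quad\text{a.s., for every }Z_0\in\M_0 .
\end{equation}
To pass to continuous time we use Lemma \ref{induction}(i), which gives
\begin{equation}\label{between}
e^{-CR_n^2}\|\beta(n+1)\|\le\|\beta(t)\|\le e^{CR_n^2}\|\beta(n)\|,\qquad n\le t\le n+1 .
\end{equation}

\emph{Step 3: the case $\lambda>0$.} Let $r_0>0$. Since $r_0\|\beta(n)\|=r_n\le R_n$, we have $\limsup\frac1n\log\|\beta(n)\|\le0$. By \eqref{slln}, every limit point $\pi$ of $(\pi_n)$ has $\pi H\ge0$. By \eqref{avg}, this forces $\pi(\M_0)=0$.

The set $\mathcal I_+$ of invariant measures with $\pi(\M_0)=0$ is thus nonempty. By \eqref{avg} it is the set of invariant measures with $\pi H=0$, so it is compact by \eqref{invbound}. The functions $\pi\mapsto\pi(r\le s)$ are upper semicontinuous on $\mathcal I_+$ and decrease to $0$ as $s\downarrow0$. By Dini's theorem, there is $s>0$ such that $\pi(r\le s)\le\delta/2$ on $\mathcal I_+$. The Portmanteau theorem gives $\limsup_n\pi_n(r\le s)\le\delta/2$ almost surely.

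By \eqref{slln}, the set of $n$ with $R_n^2>2C/\delta$ has upper density at most $\delta/2$. The persistence statement now follows from \eqref{between}, with $c_\delta$ independent of $X_0$. To obtain $\mu_+$, push any $\pi\in\mathcal I_+$ forward to the variables $(u,rb)$ and average its evolution over $t\in[0,1]$.

\emph{Step 4: the case $\lambda<0$.} Let $X_0$ satisfy $K_0<\infty$ and $B_0\neq0$. Let $\tilde u$ be the kinematic velocity started from $u_0$, and put $\tilde B=S^{\tilde u}B_0$. By \eqref{kin}, \eqref{between} and Lemma \ref{induction}(ii), $\|\tilde B(t)\|_3$ decays exponentially almost surely.

The pair $(\tilde u,\tilde B)$ solves \eqref{MHD} with the noise $W^g$, where $\eps Qg=-N(\tilde B)$. We have just shown that $\int_0^\infty\|g\|^2dt<\infty$ almost surely. By Lemma \ref{girsanov}, the true solution started from $X_0$ satisfies $B(t)\to0$ with positive probability.

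A stationary sequence $r_n>0$ tends to zero with probability zero. Hence no invariant measure charges $\M_+$. By \eqref{slln}, \eqref{avg} and \eqref{between}, $\frac1t\log\|B(t)\|\to\lambda$ almost surely for every $X_0$ with $B_0\ne0$. Every stationary measure is therefore carried by $\{B=0\}$, and Lemma \ref{unique} completes the proof. \qed

\subsection{Proof of Theorem \ref{robust}}
We apply Lemma \ref{line} once more, now on the long interval $[0,T]$ with $T=\lceil\ell^3\rceil$. Throughout, $\eps$ is small and constants are independent of $\eps$.

Start the chain from an invariant measure on $\M_0$. By Lemmas \ref{tight} and \ref{exponent},
\begin{equation}\label{stat}
\E\log\|\beta(T)\|=\lambda T,\qquad\E\big(\log\|\beta(T)\|\big)^2\le\ell^C .
\end{equation}
It\^o's formula for $\|u-\bar u\|^2$, together with \eqref{stable} and stationarity, gives $\E|u-\bar u|_T^2\le C\eps^2T$. Define
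\[
\Omega_0=\big\{|u-\bar u|_T\le\eps^{1/2},\ \max_{n<T}R_n\le\eps^{-1}\big\}.
\]
By \eqref{invbound} and Chebyshev's inequality,
\begin{equation}\label{rare}
\Prb(\Omega_0^c)+\Prb(\Lambda(b_0)>\eps^{-1})\le\ell^C\eps .
\end{equation}
We condition on $Z_0$ and assume $\Lambda(b_0)\le\eps^{-1}$. Let $\varphi$ be a unit eigenvector of $L^*$ whose eigenvalue has real part $\lambda_0$, and put
\[
F(w)=e^{-\lambda_0T}\ip{S^w_Tb_0}{\varphi}.
\]

\emph{Step 1: a favourable path.} The unit sphere of $\Pi_1\Hh$ is compact. By Lemma \ref{irreducible}, continuity and density, there are $c_1>0$ and finitely many real piecewise constant paths $h^{(j)}$ with smooth values that have the following property. Every unit vector $b$ within distance $c_1$ of this sphere satisfies $|\ip{S_1^{h^{(j)}}b}{\varphi}|\ge c_1$ for some $j$.

We build a path $h$ in four pieces.
\begin{itemize}
\item On $[0,1]$, use the field from Lemma \ref{good}. At time $1$ the magnetic field has norm at most $C$, and its projection by $\Pi_1$ has norm at least $c\eps^7$.
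\item On $[1,1+T_1]$, with $T_1=\lceil C_1\ell\rceil$, put $h=0$. The modes with $|k|=1$ decay at rate $\eta$, and all others at rate at least $2\eta$. If $C_1$ is large, the final direction is within $c_1$ of the sphere, and the final norm is at least $e^{-C\ell}$.
\item On $[1+T_1,t_0]$, with $t_0=T_1+2$, use the appropriate $h^{(j)}$.
\item On $[t_0,T]$, put $h=\bar u$.
\end{itemize}
Then $|F(h)|\ge e^{-C\ell}$.

\emph{Step 2: an upper bound.} The operator $L$ generates a compact analytic semigroup. Hence there is $d$ such that $\|e^{tL}\|\le Ge^{\lambda_0t}$ for $t\le T$, with $G=CT^d$. For a large constant $C_2$, let
\[
\mathcal O=\big\{w\in\U_T:\ |w|_{t_0}^2\le C_2t_0,\ \ \|w-\bar u\|_{L^2(t_0,T;\Hh^2_\C)}\le\eps^{1/4}\big\}.
\]
Let $w\in\mathcal O$ and $a_n=\|w-\bar u\|_{L^2(n,n+1;\Hh^2_\C)}$. For $n\ge t_0$, Lemma \ref{induction}(i) gives $\|S^w_{n,n+1}-e^L\|\le Ca_n$. Expanding the product of these operators, and using $G\sum_{n\ge t_0}a_n\le G\sqrt T\eps^{1/4}\to0$, we get
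\[
\|S^w_{t_0,T}\|\le Ge^{\lambda_0(T-t_0)}\prod_{n=t_0}^{T-1}(1+CGa_n)\le2Ge^{\lambda_0(T-t_0)} .
\]
Since also $\|S^w_{t_0}\|\le e^{Ct_0}$, we conclude that $|F|\le e^{C\ell}$ on $\mathcal O$. The set $\mathcal O$ contains the ball of radius $\eps^{1/4}$ about $h$. By Cauchy's estimate, $F$ has Lipschitz constant at most $e^{C\ell}$ on the ball of half this radius.

\emph{Step 3: conclusion.} Define $y$ by \eqref{filter} with $\kappa=e^{C_3\ell}$. If $C_3$ is large, then \eqref{filterbounds} shows that on $\Omega_0$ we have $|u-y-h|_T\le\eps^{1/2}$ and $|F(u-y)|\ge|F(h)|/2$. The first inequality gives
\[
|y|_{t_0}\le C\sqrt{t_0},\qquad \|y\|_{L^2(t_0,T;\Hh^2)}\le2\eps^{1/2},
\]
with $C$ independent of $C_2$. So $u+\delta y\in\mathcal O$ for $|\delta|\le12$. Thus (a) and (b) of Lemma \ref{line} hold with $M=C\ell$. Since $B=0$, \eqref{shift} and \eqref{filterbounds} give (c) with $J=e^{C\ell}$.

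Apply Lemma \ref{line} with $t=C_4\ell^2$, where $C_4$ is large, and integrate over $Z_0$. By \eqref{rare},
\[
\Prb\big(\log\|\beta(T)\|<\lambda_0T-C_4\ell^2\big)\le\ell^C\eps .
\]
Together with \eqref{stat} and the Cauchy--Schwarz inequality, this gives
\[
\lambda T\ge(1-\ell^C\eps)(\lambda_0T-C_4\ell^2)-\ell^C\eps^{1/2}.
\]
Divide by $T$ and let $\eps\to0$. \qed

\section{Example: ABC Forcing}\label{sec:ex}

Consider the Arnold--Beltrami--Childress field
\[
U(x)=(\sin x_3+\cos x_2,\ \sin x_1+\cos x_3,\ \sin x_2+\cos x_1),
\]
which satisfies $\curl U=U$. For an integer $n\ge3$ put
\[
\bar u(x)=2\eta\,n^{1/2}U(nx),\qquad f=(\nu_0n^2+\nu n^6)\,\bar u .
\]

\begin{thm}\label{abc}
Fix $\nu_0\ge0$, $\nu,\eta>0$ and $Q$ as in Assumption \ref{as1}. For every sufficiently large $n$ there is $\eps_0>0$ such that $\lambda\ge\eta$ for all $0<\eps<\eps_0$. Consequently, every nonzero magnetic field persists in the sense of Theorem \ref{main}(i), and \eqref{MHD} has at least two stationary measures.
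\end{thm}

\begin{proof}
We check the hypotheses of Theorem \ref{robust}. Since $\bar u$ is a Beltrami field, $N(\bar u)=0$ and $f=D\bar u$. Moreover,
\[
|\ip{w\cdot\nabla\bar u}{w}|=|\ip{N(w)}{\bar u}|\le C\|w\|_3^2\|\bar u\|_{-2}\le C\eta\,n^{-3/2}\|w\|_3^2 ,
\]
with an absolute constant $C$. So \eqref{stable} holds for large $n$.

It remains to show that $\lambda_0\ge2\eta$. This is the classical $\alpha$-effect \cite{Rob,Chi}, and we include the short computation. Write $L=\eta(\mathcal T-A)$ with $\mathcal T=T_{\bar u/\eta}$. Fix $k=(0,0,1)$ and work in the invariant subspace of fields with frequencies in $k+n\mathbb Z^3$. Let $\Pi$ be the projection onto the frequency $k$.

For $|\sigma-3|\le1$ put $G=(\sigma+A)^{-1}(1-\Pi)$. Then
\[
\Pi\mathcal T\Pi=0,\qquad\|\Pi\mathcal T\|\le Cn^{1/2},\qquad\|G\mathcal T\|\le Cn^{-1/2}.
\]
Eliminating the component $(1-\Pi)B$ from $(\sigma+A)B=\mathcal TB$, we see that $\eta\sigma$ is an eigenvalue of $L$ whenever $\sigma+1$ is an eigenvalue of the $2\times2$ matrix
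\[
M_n(\sigma)=\Pi\mathcal T(1-G\mathcal T)^{-1}G\mathcal T\Pi=\Pi\mathcal TG\mathcal T\Pi+O(n^{-1/2}).
\]
For a unit vector $a\perp k$ we have
\[
G\mathcal T(ae^{ik\cdot x})=2n^{-1/2}(a\cdot\nabla U)(nx)\,e^{ik\cdot x}+O(n^{-3/2}).
\]
A direct calculation shows that the mean of $U\times(a\cdot\nabla U)$ is $-a$. Hence $M_n(\sigma)a\to-4ik\times a$, uniformly in $\sigma$. The limiting matrix has eigenvalues $\pm4$, so
\[
\det(\sigma+1-M_n(\sigma))\to(\sigma+1)^2-16 .
\]
By Hurwitz's theorem, the determinant has a zero $\sigma_n\to3$. Thus $\lambda_0\ge2\eta$ for large $n$, and the result follows from Theorems \ref{robust} and \ref{main}.
\end{proof}

\begin{rem}
We do not know whether $\mu_+$ is unique, or whether Theorem \ref{main} holds with ordinary viscosity alone. In that case even the non-vanishing of $B$ in finite time is unclear for weak solutions.
\end{rem}

\end{document}
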